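\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\vr}{\varrho}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Singular set of minimizing harmonic maps]{Analyticity of the singular set of minimizing harmonic maps into $S^2$ and $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be an energy minimizing map from a domain of $\RR^n$ into $S^m$, where $m=2$ or $3$. We prove that its singular set is a real-analytic submanifold of codimension $m+1$, apart from a closed set of codimension at least $m+2$. If $n=4$ and $m=2$, we also prove that the tangent map is unique at every point, and that the singular set is a locally finite graph with analytic edges. The proof is by Fuchsian reduction, with $u/|\nabla u|$ in the role that the hyperbolic radius has in the Loewner-Nirenberg problem.
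\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $m=2$ or $3$, let $\Omega\subset\RR^n$ be open, and assume that $k:=n-m-1\geq1$. A \emph{minimizer} is a map $u\in W^{1,2}_{\rm loc}(\Omega,S^m)$ which minimizes $\int|\nabla u|^2$, for its own boundary values, on every ball compactly contained in $\Omega$. It solves
\begin{equation}\label{eq:hm}
\Delta u+|\nabla u|^2u=0,
\end{equation}
and is smooth outside a closed set $\Sigma=\Sigma(u)$ of Hausdorff dimension at most $k$ \cite{SU1,SU2}. A \emph{tangent map} at $p$ is a limit of $u(p+\rho_i\,\cdot)$ with $\rho_i\to0$.

An affine map $\ell:\RR^n\to\RR^{m+1}$ is \emph{normalized} if its linear part $A$ satisfies $AA^T=I$. We then call $\ell/|\ell|$ a \emph{model}, and the $k$-plane $\ell^{-1}(0)$ its \emph{axis}. Let $\Sigma_*$ be the set of points at which at least one tangent map is a model, and let $d(x)=\dist(x,\Sigma)$.

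\begin{theorem}\label{th:1}
$\Sigma_*$ is a real-analytic embedded submanifold of dimension $k$. The set $\Sigma\setminus\Sigma_*$ is closed in $\Omega$, has dimension at most $k-1$, and is discrete if $k=1$. There is a real-analytic matrix-valued function $A$ on $\Sigma_*$, with $AA^T=I$ and $\ker A(p)=T_p\Sigma_*$, such that, for every $\alpha<1$ and locally uniformly along $\Sigma_*$,
\[
u(x)=A(p)\frac{x-p}{d(x)}+O(d(x)^\alpha),
\]
where $p$ is the point of $\Sigma$ nearest to $x$.
\end{theorem}

In the lowest dimension, we can treat the remaining points too.

\begin{theorem}\label{th:2}
Let $n=4$ and $m=2$. Then the tangent map is unique at every $p\in\Sigma$. Near $p$, the set $\Sigma$ consists of $p$ and of finitely many arcs (possibly none) which leave $p$ in distinct directions. They are of class $C^1$ up to $p$, and real-analytic elsewhere.
\end{theorem}

\subsection{Motivation}
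These statements answer, for the targets considered, two standard questions.
\begin{itemize}
\item How regular is the singular set? No equation for $\Sigma$ is given, and singular sets in related problems can be wild: for stable minimal hypersurfaces in smooth metrics, any closed subset of a plane of suitable dimension occurs \cite{S7}.
\item Are tangent maps unique at non-isolated singularities? For analytic targets, uniqueness holds when one tangent map is smooth away from the origin \cite{S1}. For smooth targets, it may fail even then \cite{W}.
\end{itemize}
Maps into $S^2$, which arise in the theory of liquid crystals \cite{BCL}, are the basic test case for both.

\subsection{Earlier results}
When $k=0$, all nonconstant tangent maps are models. This is due to Brezis, Coron and Lieb \cite{BCL} for $m=2$, and to Nakajima \cite{Na} for $m=3$. The bound on the dimension of $\Sigma\setminus\Sigma_*$ is a known consequence.

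For $n=4$ and $m=2$, Hardt and Lin \cite{HL} showed that $\Sigma$ is locally made of finitely many points and H\"older continuous curves. Mi\'skiewicz \cite{Mi} extended the H\"older regularity of the top-dimensional part to higher dimensions and to other targets. Rectifiability of $\Sigma$ was proved by Simon \cite{S3} for analytic targets, and by Naber and Valtorta \cite{NV} in general.

The closest result is due to Simon. For $m=2$, he stated in \cite{S4} that $\Sigma$ is a $C^{1+\mu}$ manifold, for some $\mu>0$, outside a closed set of dimension at most $n-4$, which is discrete if $n=4$; compare \cite{S2}. We do not use this statement, and claim no priority for that degree of regularity. To our knowledge, neither the $C^2$ regularity of $\Sigma_*$, nor the uniqueness of tangent maps at the points where singular curves meet, has been proved before.

Among related problems, analyticity is known for branch sets of two-valued harmonic functions with constant frequency \cite{Kr}, and a $C^{2+\alpha}$ result for mean curvature flow is given in \cite{SWX}.

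\subsection{Method of proof}
We follow the strategy of Kichenassamy \cite{Ki} for the Loewner-Nirenberg problem. The singular solution is traded for a renormalized unknown, there the hyperbolic radius, which solves a Fuchsian equation. The linear model of that equation is related to the Laplacian, and remainders are controlled by barriers which are powers of the distance. In \cite{Ki} the singular set is given. Here it is unknown, and will be recovered as the zero set of the renormalized unknown
\[
F:=\sqrt m\,\frac{u}{|\nabla u|},\qquad F:=0\text{ on }\Sigma.
\]
For a model, $F$ is just $\ell$. We therefore measure the deviation from the models by the scale-invariant quantity
\[
E:=|F|\,|\nabla^2F|+|G_F-I|,\qquad G_F:=\nabla F\,\nabla F^T.
\]
We say that $u$ is \emph{$\delta$-flat} in a ball if $F$ is defined and continuous there, and $E\leq\delta$ off $\Sigma$.

For any smooth $u$ with $|u|=1$, and any smooth $\vr>0$, the map $V=\vr u$ satisfies
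\begin{equation}\label{eq:fr}
\vr\Delta V-2(G_V-I)u=\vr^2(\Delta u+|\nabla u|^2u)
+\bigl[\vr\Delta\vr-\vr^2|\nabla u|^2-2(|\nabla\vr|^2-1)\bigr]u,
\end{equation}
because $G_Vu=|\nabla\vr|^2u+\vr\nabla\vr\cdot\nabla u$. The first term on the right is orthogonal to $u$. The second vanishes exactly when $w=1/\vr$ solves an equation of Loewner-Nirenberg type,
\begin{equation}\label{eq:LN}
\Delta w+|\nabla u|^2w=2w^3.
\end{equation}
Write $x=(\xi,y)\in\RR^{m+1}\times\RR^k$, $r=|\xi|$, $\theta=\xi/r$, and let $\varphi$ be the model $x\mapsto\theta$. The linearization of the left-hand side of \eqref{eq:fr} at $V=\xi$ is the Fuchsian operator
\[
Lf:=r\Delta f-2S(f)\theta,\qquad S(f):=\nabla_\xi f+(\nabla_\xi f)^T.
\]

After a rigid motion and a dilation, the following holds at any point of $\Sigma_*$, with $\ep$ as small as we wish:
\[
(H_\ep)\qquad u\text{ is a minimizer in }B_4,\quad 0\in\Sigma,\quad\|u-\varphi\|_{W^{1,2}(B_4)}\leq\ep.
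\]
Fix $\alpha\in(0,1)$. Theorem \ref{th:1} is obtained from the next four statements.

\begin{theorem}\label{th:I}
For every $\delta>0$, there is an $\ep>0$ such that $(H_\ep)$ implies that $u$ is $\delta$-flat in $B_1$.
\end{theorem}

In Theorems \ref{th:II}--\ref{th:IV}, we assume $(H_\ep)$ with $\ep$ small. This $\ep$, and all constants and radii, depend only on $n$, $\alpha$ and the order of differentiation.

\begin{theorem}\label{th:II}
$F$ is bounded in $C^{1+\alpha}(B_{1/8})$, and satisfies there
\begin{equation}\label{eq:dec}
|G_F-I|\leq C|F|^\alpha,\qquad |F|^{j-1}|\nabla^jF|\leq C_j|F|^\alpha\quad(j\geq2).
\end{equation}
\end{theorem}

\begin{theorem}\label{th:III}
Near the origin, there is a map $V=F/(1+z)$, with $z=O(|F|^\alpha)$, which is bounded in $C^{1+\alpha}$, satisfies \eqref{eq:dec}, has the same gradient as $F$ on $\Sigma$, and solves
\begin{equation}\label{eq:V}
|V|\Delta V=2(G_V-I)u\quad\text{off }\Sigma.
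\end{equation}
\end{theorem}

\begin{theorem}\label{th:IV}
Choose the axes so that $\nabla F(0)=(I,0)$. Near the origin, the map $x\mapsto(V(x),y)$ has an inverse $(\zeta,y)\mapsto(\zeta-h(\zeta,y),y)$. The functions $h$ and $\nabla h$ are real-analytic in $y$, uniformly in $\zeta$, including $\zeta=0$. In particular, $|\nabla_y^j\nabla h|\leq C_j$ for every $j$.
\end{theorem}

This tangential regularity allows us to adapt the \L ojasiewicz inequality of \cite{S1} to tangent maps with singular rays. That is the main step towards Theorem \ref{th:2}.

\begin{theorem}\label{th:V}
Let $\psi:\RR^4\to S^2$ be a minimizer which is homogeneous of degree zero. There are $\ep,C>0$ and $\gamma\in(0,1)$ such that every minimizer $u$ with $\|u-\psi\|_{W^{1,2}(B_4)}\leq\ep$ satisfies
\[
\int_{B_1}|\nabla u|^2-\int_{B_1}|\nabla\psi|^2\leq C\,\|x\cdot\nabla u\|_{L^2(B_2\setminus B_{1/2})}^{1+\gamma}.
\]
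\end{theorem}

\subsection{Organization of the paper}
The facts we quote about minimizers are listed in Section \ref{sec:back}, and Theorem \ref{th:I} is derived from them in Section \ref{sec:comp1}.

Section \ref{sec:L} contains a Liouville theorem and a Schauder estimate for $L$.

Theorems \ref{th:II}, \ref{th:III}, \ref{th:IV} and \ref{th:V} occupy Sections \ref{sec:comp2}, \ref{sec:V}, \ref{sec:an} and \ref{sec:loj}.

The two main theorems are deduced in Section \ref{sec:end}.

\section{Background results on minimizers}\label{sec:back}

Let $\Theta(u;p,\rho)=\rho^{2-n}\int_{B_\rho(p)}|\nabla u|^2$. ``Homogeneous'' will mean homogeneous of degree zero. For (A)--(C), see \cite{SU1,Lu} and \cite[Chapters 2 and 3]{S5}.

\smallskip
(A) Minimizers are stationary: for all $Y\in C_c^\infty(\Omega,\RR^n)$,
\begin{equation}\label{eq:stat}
\int|\nabla u|^2\Div Y-2\sum_{i,j}\pa_iu\cdot\pa_ju\,\pa_iY_j=0.
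\end{equation}
Consequently,
\begin{equation}\label{eq:mon}
\Theta(u;0,\rho_2)-\Theta(u;0,\rho_1)=2\int_{B_{\rho_2}\setminus B_{\rho_1}}|x|^{-n}|x\cdot\nabla u|^2
\end{equation}
and, for almost every $\rho$,
\begin{equation}\label{eq:poh}
(n-2)\Theta(u;0,\rho)=\rho^{3-n}\int_{\pa B_\rho}|\nabla u|^2-2|\pa_\rho u|^2.
\end{equation}
The density $\Theta(u;p)=\lim_{\rho\to0}\Theta(u;p,\rho)$ is upper semicontinuous, and is positive exactly on $\Sigma$.

\smallskip
(B) A sequence of minimizers with locally bounded energies has a subsequence which converges strongly in $W^{1,2}_{\rm loc}$ to a minimizer. The convergence is smooth near every regular point of the limit.

\smallskip
(C) Tangent maps are homogeneous minimizers. If $\psi$ is a homogeneous minimizer, it is invariant under translation along every $p$ such that $\Theta(\psi;p)\geq\Theta(\psi;0)$. Its tangent maps at any $p\neq0$ are invariant along $p$.

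\smallskip
(D) A homogeneous minimizer $\RR^n\to S^m$ which is invariant along a $k$-dimensional subspace is a constant or a model; see \cite{BCL} for $m=2$, and \cite{SU2,Na} for $m=3$. By the stratification theorem \cite[\S3.4]{S5}, it follows that $\dim(\Sigma\setminus\Sigma_*)\leq k-1$.

\smallskip
We write $[\,\cdot\,]_\alpha$ for the H\"older seminorm, and will often use an elementary remark: if $|g|\leq Cd^\alpha$, where $d$ is the distance to a closed set, and if $[g]_\alpha\leq C$ on each ball $B_{d(x)/4}(x)$, then $g$ is of class $C^\alpha$. The second condition holds if $|\nabla g|\leq Cd^{\alpha-1}$. In particular, $[g\theta]_\alpha\leq C[g]_\alpha$ when $g$ vanishes for $r=0$.

\section{First compactness argument and proof of Theorem \ref{th:I}}\label{sec:comp1}

The ideas of this section are those of \cite{HL,Mi}. Let $\Theta_0=\Theta(\varphi;0)$ and $\Sigma^+(u)=\{p:\Theta(u;p)\geq\Theta_0\}$. This set is closed, and $\Sigma_*\subset\Sigma^+\subset\Sigma$. Let $\mathcal M$ be the compact set of models whose axis contains the origin.

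\begin{lemma}\label{lem:gap}
If minimizers $u_i$ converge to a model in $W^{1,2}$ near a point $p$ of its axis, then $\dist(p,\Sigma^+(u_i))\to0$.
\end{lemma}
\begin{proof}
We may take the model to be $\varphi$, and $p=0$. Fix a small $s>0$. By (B), for large $i$, $u_i$ has degree one on every sphere $\{r=s\}\times\{y\}$ with $|y|\leq s$. Each disc $\{r<s\}\times\{y\}$ therefore meets $\Sigma(u_i)$. By (D), almost every such disc meets $\Sigma_*(u_i)$.
\end{proof}

\begin{lemma}\label{lem:iso}
There is a $c>0$ with the following property: if $\psi$ is a homogeneous minimizer with $\Theta(\psi;0)=\Theta_0$, whose distance to $\mathcal M$ in $L^2(B_1)$ is at most $c$, then $\psi\in\mathcal M$.
\end{lemma}
\begin{proof}
Consider a sequence of such maps whose distance to $\mathcal M$ tends to zero. By (B) and Lemma \ref{lem:gap}, along a subsequence, they have $k$ linearly independent points of density at least $\Theta_0$. By (C) and (D), they are models.
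\end{proof}

\begin{lemma}\label{lem:all}
Let $u_i\to\varphi$ in $W^{1,2}(B_4)$ be minimizers, $p_i\in\Sigma^+(u_i)\cap B_3$, and $\rho_i\to0$. Then a subsequence of $u_i(p_i+\rho_i\,\cdot)$ converges to an element of $\mathcal M$.
\end{lemma}
\begin{proof}
We may assume that $p_i$ converges; by (B), the limit is on the axis. For each $R>0$ and large $i$,
\[
\Theta_0\leq\Theta(u_i;p_i,R\rho_i)\leq\Theta(u_i;p_i,\tfrac12)\to\Theta_0.
\]
Thus, whatever the sequence $\rho_i\to0$, every subsequential limit is a homogeneous minimizer of density $\Theta_0$. Let $D_i(\rho)$ be the distance from $u_i(p_i+\rho\,\cdot)$ to $\mathcal M$ in $L^2(B_1)$. It is continuous in $\rho$, and tends to zero locally uniformly on $(0,\frac12]$. If $D_i(\rho_i)\geq c'$ along a subsequence, with $0<c'\leq c$, there are $\rho_i'\to0$ with $D_i(\rho_i')=c'$. The corresponding limit contradicts Lemma \ref{lem:iso}.
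\end{proof}

Now let $u_i\to\varphi$ in $W^{1,2}(B_4)$, $x_i\in B_1\setminus\Sigma^+(u_i)$, and $\rho_i=\dist(x_i,\Sigma^+(u_i))$. We claim that, along a subsequence, $x_i$ is a regular point, $\nabla u_i(x_i)\neq0$, and
\[
E_i(x_i)\to0,\qquad|F_i(x_i)|/\rho_i\to1.
\]
By Lemma \ref{lem:gap} and (B), $\Sigma^+(u_i)$ converges locally to the axis. If $\rho_i\to\rho>0$, we may therefore assume that $x_i$ tends to a point where $r=\rho$, and the claim follows from smooth convergence. If $\rho_i\to0$, we apply the same reasoning to $u_i(p_i+\rho_i\,\cdot)$, where $p_i\in\Sigma^+(u_i)$ is nearest to $x_i$, using Lemma \ref{lem:all}.

Hence, if $\ep$ is small, we have in $B_1$ that $\Sigma=\Sigma^+$, that $E\leq\delta$, and that $|F|\leq2\dist(\cdot,\Sigma^+)$. The last inequality shows that $F$ is continuous. Theorem \ref{th:I} is proved.

\section{The model operator $L$}\label{sec:L}

\subsection{Separation of variables}
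Let $P_u=I-u\otimes u$ and $P=P_\theta$. Given $f$ with values in $\RR^{m+1}$, we view $t=Pf$ as a vector field on $S^m$ depending on $(r,y)$. The variation of $V/|V|$ at $V=\xi$ in the direction $f$ is $v=t/r$. Linearizing \eqref{eq:fr}, we find $PLf=r^2P\Delta v+mv$. Since $P\Delta_{S^m}t=-\nabla^*\nabla t-t$, where $\nabla^*\nabla$ is the connection Laplacian of $S^m$, the equation $PLf=0$ reads
\begin{equation}\label{eq:t}
\cD t=r^{-2}\cK t,\qquad\cD:=\pa_r^2+\frac{m-2}r\pa_r+\Delta_y,\quad\cK:=\nabla^*\nabla-1.
\end{equation}
Now $\cK+m$ is the Hodge Laplacian, whose eigenvalues on vector fields are $l(l+m-1)$ and $(l+1)(l+m-2)$, $l\geq1$. Accordingly, we split
\begin{equation}\label{eq:split}
t=Pa(r,y)+rR(r,y)\theta+t',
\end{equation}
where $a\in\RR^{m+1}$, $R$ is antisymmetric, and $t'$ is orthogonal in $L^2(S^m)$ to all fields of the first two kinds. On the three components, we have $\cK=0$, $\cK=m-2$ and $\cK\geq m+2$ respectively. Note that $a$ is a constant multiple of $\int_{S^m}Pf\,d\theta$.

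\subsection{A Liouville theorem}
\begin{lemma}\label{lem:liou}
Let $f$ be of class $C^2$ on $\{r>0\}$, with $PLf=0$ and
\[
r|\nabla^2f|+|S(f)|\leq C(1+r^\alpha).
\]
If $m=2$, assume also that
\begin{equation}\label{eq:neu}
\pa_ra(r,\cdot)\to0\text{ in the sense of distributions, as }r\to0.
\end{equation}
Then $Pf=P\ell_0$ for some affine map $\ell_0$ with $S(\ell_0)=0$.
\end{lemma}
\begin{proof}
Join $x$ to a fixed point by moving radially out to $r=1+|x|$, then at constant $r$, then radially again. This gives
\[
|\nabla f|\leq C\bigl((1+|x|)^\alpha+|\log r|\bigr).
\]
Hence $f$ extends continuously to $\RR^n$, and $|f|\leq C(1+|x|)^{1+\alpha}$. We examine the three terms of \eqref{eq:split}.

We have $\cD a=0$. Thus $a(|\xi'|,y)$ is continuous on $\RR^{m-1}\times\RR^k$, and harmonic for $\xi'\neq0$. It is harmonic everywhere: if $m=3$, because $\{\xi'=0\}$ has codimension two, and if $m=2$, by \eqref{eq:neu}. Its growth forces it to be affine. Being even in $\xi'$, it depends only on $y$.

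Next, \eqref{eq:t} gives $R_{rr}+mR_r/r+\Delta_yR=0$, so that $R(|\xi|,y)$ is harmonic in $\RR^n$ off the axis. Constants do not contribute to $R$, so $|R|$ is bounded by a multiple of the maximum of $|\nabla f|$ on the sphere with the same $(r,y)$. The logarithmic singularity is removable, and the growth is sublinear. Hence $R$ is constant.

Finally, on that sphere, $\nabla_\xi f$ differs from a constant antisymmetric matrix by $O(1+r^\alpha)$. Therefore $z:=\|t'\|_{L^2(S^m)}\leq Cr(1+r^\alpha)$. Where $z>0$, we have $\cD z\geq(m+2)z/r^2$. Consider the barrier
\begin{equation}\label{eq:Z}
Z:=1+r^2+\frac{|y|^2}{2k},\qquad\cD Z=2m-1<(m+2)Z/r^2.
\end{equation}
For $\kappa>0$, the function $z-\kappa Z$ is negative for small $r$ and near infinity, and cannot have a positive maximum. Letting $\kappa\to0$, we obtain $t'=0$.
\end{proof}

\subsection{A Schauder estimate}
Let $X$ be the Banach space of maps $f\in C^{1+\alpha}(\RR^n,\RR^{m+1})$, supported in $\overline B_1$ and of class $C^2$ for $r>0$, such that $r\nabla^2f$ extends to a $C^\alpha$ function vanishing for $r=0$. Its norm is
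\[
\|f\|_X=[\nabla f]_\alpha+[r\nabla^2f]_\alpha.
\]
It is the counterpart of the space $C_\sharp^{2+\alpha}$ of \cite{Ki}. For a continuous function $H$, put $H_0(\xi,y)=H(0,y)$, and define
\[
L'f:=r\Delta f-2\bigl(S(f)-S(f)_0\bigr)\theta.
\]

\begin{theorem}\label{th:L}
For $f\in X$, we have $\|f\|_X\leq C\bigl([L'f]_\alpha+[S(f)_0]_\alpha\bigr)$.
\end{theorem}
\begin{proof}
We argue by scaling, as in \cite{S6}. Let $K(f)=\sup r^{1-\alpha}|\nabla^2f|$. Integrating along paths which first move away from the axis, we get $[\nabla f]_\alpha\leq CK(f)$. Hence $[r\Delta f]_\alpha\leq CK(f)+[L'f]_\alpha$. The interior Schauder estimates on the balls $B_{r/2}(x)$, applied to $f$ minus an affine map, then give
\begin{equation}\label{eq:K}
\|f\|_X\leq C\bigl(K(f)+[L'f]_\alpha\bigr).
\end{equation}

If the theorem fails, there are therefore $f_i$ with $K(f_i)=1$ and $[L'f_i]_\alpha+[S(f_i)_0]_\alpha\to0$. All these seminorms are unchanged by translations in $y$, by the dilations $f\mapsto s^{-1-\alpha}f(s\,\cdot)$, and by the addition of affine maps. Giving up the condition on the support, we may assume that $|\nabla^2f_i|\geq\frac12$ at a point with $r=1$, $y=0$, and that $f_i$ and $\nabla f_i$ vanish at the origin. Then $L'f_i$ and $S(f_i)_0$ tend to zero locally uniformly. By \eqref{eq:K}, a subsequence converges in $C^1_{\rm loc}(\RR^n)$ and in $C^2_{\rm loc}(\{r>0\})$. The limit $f$ is not affine, and satisfies
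\[
Lf=0,\qquad r|\nabla^2f|+|S(f)|\leq Cr^\alpha.
\]
As $r\to0$, $\pa_ra$ tends to a multiple of $\int P\nabla_\xi f(0,y)\theta\,d\theta$, which is zero because the integrand is odd. Lemma \ref{lem:liou} thus gives $f=\ell_0+g\theta$, with $g$ scalar.

Since $g\theta$ is continuous, $g$ vanishes on the axis. Since $2g_r=\theta\cdot S(f)\theta$, we have $|g|\leq Cr^{1+\alpha}$. The equation $\theta\cdot Lf=0$ is
\[
\Delta g-\frac4rg_r-\frac m{r^2}g=0.
\]
On the barrier \eqref{eq:Z}, this operator gives $2m-5-mZ/r^2<0$. The maximum principle yields $|g|\leq\kappa Z$ for every $\kappa>0$. Hence $f=\ell_0$, a contradiction.
\end{proof}

\section{Second compactness argument and proof of Theorem \ref{th:II}}\label{sec:comp2}

\subsection{Consequences of flatness}
From now on, $\vr=|F|=\sqrt m/|\nabla u|$ and $G=G_F$. From $\vr\nabla u=P_u\nabla F$ and $\vr^2=|F|^2$, we obtain
\begin{equation}\label{eq:rho}
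\tr\bigl(P_u(G-I)\bigr)=0,\qquad|\nabla\vr|^2=1+u\cdot(G-I)u,\qquad\vr\Delta\vr=m+F\cdot\Delta F.
\end{equation}
Fix a small $\delta_1=\delta_1(n)$, and let $u$ be a minimizer which is $\delta_1$-flat in a ball. Then $F$ is $2$-Lipschitz, and $|\nabla\vr|\geq\frac12$ off $\Sigma$. The balls in the next lemma are understood to lie in the given one.

\begin{lemma}\label{lem:loc}
{\rm(i)} If $E\leq\ep\leq\delta_1$ on $B_{\vr(x)/4}(x)$, then $\vr^{j-1}|\nabla^jF|\leq C_j\ep$ at $x$, for $j\geq2$.

{\rm(ii)} If $m=2$ and $u$ is $\delta_1$-flat in $B_{2s}$, then $\int_{B_s}\vr^{-5/2}\leq C(n,s)$.
\end{lemma}
\begin{proof}
(i) Scale so that $\vr(x)=1$. Let $\ell$ be the normalized affine map with $\ell(x)=F(x)$ and $\nabla\ell=G^{-1/2}\nabla F(x)$. Then $F-\ell=O(\ep)$ on the ball. The harmonic maps $u$ and $\psi=\ell/|\ell|$ have bounded gradients, hence bounded derivatives of all orders in the interior. Their difference is $O(\ep)$ and solves a linear elliptic system, so its derivatives are $O(\ep)$ near $x$. The same then holds for $F-\ell=\sqrt m\,(u/|\nabla u|-\psi/|\nabla\psi|)$.

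(ii) By \eqref{eq:rho}, $\Delta\vr^{-1/2}=(-\frac14+O(E))\vr^{-5/2}\leq-\frac18\vr^{-5/2}$. Let $\Gamma$ be smooth, concave and nondecreasing, equal to the identity on $[0,M]$, and eventually constant. Then $\Gamma(\vr^{-1/2})$ is smooth and superharmonic, also across $\Sigma$. Testing with $\chi^{10}$, where $0\leq\chi\leq1$ is a cut-off function, and letting $M\to\infty$, we find
\[
\int\chi^{10}\vr^{-5/2}\leq C\int\chi^8\vr^{-1/2}\leq C\Bigl(\int\chi^{10}\vr^{-5/2}\Bigr)^{1/5}.
\]
The middle term is finite because $\nabla u\in L^2$, and the bound follows.
\end{proof}

\subsection{Improvement of flatness}
\begin{lemma}\label{lem:imp}
There are $\Lambda>1$ and $\delta_0\in(0,\delta_1]$ with the following property. Let $\vr(x)=s>0$ and $0<\ep\leq\delta_0$. If $u$ is $\delta_1$-flat in $B_{\Lambda s}(x)$, and $E\leq\ep\max(1,(\vr/s)^\alpha)$ there, then $E(x)\leq\ep/2$.
\end{lemma}
\begin{proof}
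Otherwise, there are counterexamples $u_i$, $x_i$ with $s=1$, $\Lambda_i\to\infty$ and $\ep_i\to0$. After a rigid motion, the normalized affine map attached to $x_i$ in the proof of Lemma \ref{lem:loc} is $\xi$, and $x_i$ has $r=1$, $y=0$. Along a subsequence, $x_i\to x_\infty$, and $F_i\to F_\infty$ locally uniformly. On the component of $\{F_\infty\neq0\}$ which contains $x_\infty$, we have $\nabla^2F_i\to0$, hence $F_\infty=\xi$. This component is then open and closed in the connected set $\{r>0\}$. Therefore $F_\infty=\xi$ on $\RR^n$.

By the hypothesis and Lemma \ref{lem:loc}(i), a subsequence of $(F_i-\xi)/\ep_i$ converges in $C^\infty_{\rm loc}(\{r>0\})$ to some $f$. The quantity $r|\nabla^2f|+|S(f)|$ is at most $\max(1,r^\alpha)$, and is at least $\frac12$ at $x_\infty$. Equations \eqref{eq:hm}, \eqref{eq:fr} and \eqref{eq:rho} give
\[
PLf=0,\qquad\tr(PS(f))=0.
\]

We check \eqref{eq:neu} when $m=2$. Let $\eta\in C_c^\infty(\RR^k)$, let $e$ be a unit vector of $\RR^3\times\{0\}$, and let $0<\rho<\frac12$. In \eqref{eq:stat}, take $Y=\chi(r)\eta(y)e$, and let $\chi$ tend to the indicator function of $[0,\rho]$. For large $i$, we obtain
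\begin{equation}\label{eq:flux}
\int_{r=\rho}\eta\,\bigl(|\nabla u_i|^2\,\theta\cdot e-2\pa_ru_i\cdot\pa_eu_i\bigr)
=-2\int_{r<\rho}\sum_j\pa_eu_i\cdot\pa_{y_j}u_i\,\pa_{y_j}\eta.
\end{equation}
The left-hand side vanishes for $\varphi$. With $v=t/r$, its quotient by $\ep_i$ tends to
\[
2\iint\eta\,\bigl((\Div_{S^2}v)\,\theta\cdot e-rv_r\cdot Pe\bigr)\,d\theta\,dy
=-2\iint\eta\;t_r\cdot Pe\,d\theta\,dy=-\frac{16\pi}3\int\eta\;\pa_ra(\rho,y)\cdot e\,dy.
\]
To bound the right-hand side, start from a regular point of the domain of integration, and follow the gradient line of $\vr_i$ until $\vr_i=1$. This line has length at most $2$, and $|\nabla^2F_i|\leq\ep_i/\vr_i$ along it. It ends in a fixed compact subset of $\{r>0\}$, where $|\nabla_yF_i|\leq C\ep_i$. Hence $|\nabla_yF_i|\leq C\ep_i(1+|\log\vr_i|)$ at the starting point. The integrand is therefore at most $C\ep_i\vr_i^{-9/4}$. By Lemma \ref{lem:loc}(ii) and H\"older's inequality, the right-hand side of \eqref{eq:flux} is at most $C\ep_i\rho^{3/10}$ in absolute value, with $C$ independent of $\rho$. This proves \eqref{eq:neu}.

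Lemma \ref{lem:liou} now gives $f=\ell_0+g\theta$, and $0=\tr(PS(f))=2mg/r$. Thus $f=\ell_0$, which contradicts the lower bound at $x_\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:II}}
By Theorem \ref{th:I}, we may assume that $u$ is $\delta_0$-flat in $B_1$. Put $R_0=1$ and $R_{j+1}=R_j-\Lambda s2^{-j/\alpha}$, with $s$ so small that $R_j\geq\frac12$ for all $j$. We show by induction that
\[
E\leq\delta_0\max\bigl(2^{-j},(\vr/s)^\alpha\bigr)\quad\text{in }B_{R_j}.
\]
This is clear for $j=0$. Assume it for $j$, and let $x\in B_{R_{j+1}}\setminus\Sigma$. If $(\vr(x)/s)^\alpha\geq2^{-j}$, there is nothing to prove. Otherwise $B_{\Lambda\vr(x)}(x)\subset B_{R_j}$, and Lemma \ref{lem:imp} applies with $\ep=\delta_02^{-j}$.

Thus $E\leq C\vr^\alpha$ in $B_{1/2}$, and Lemma \ref{lem:loc}(i) gives \eqref{eq:dec} in $B_{1/4}\setminus\Sigma$. By \eqref{eq:mon}, $\int_{B_\rho(x)}\vr^{-2}\leq C\rho^{n-2}$ for balls in $B_{1/4}$, so that
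\[
\int_{B_\rho(x)\setminus\Sigma}|\nabla^2F|\leq C\int_{B_\rho(x)}\vr^{\alpha-1}\leq C\rho^{n-1+\alpha}.
\]
The closed set $\Sigma$ has zero $(n-1)$-dimensional measure, so it is removable for $W^{1,1}$. Morrey's lemma \cite[Theorem 7.19]{GT} now bounds $\nabla F$ in $C^\alpha(B_{1/8})$, and the theorem follows.

In particular, $G=I$ on $\Sigma\cap B_{1/8}$. This set is therefore a $C^{1+\alpha}$ submanifold, and $\vr$ is comparable to $d$ near the origin.

\section{Construction of $V$ and proof of Theorem \ref{th:III}}\label{sec:V}

We seek a solution of \eqref{eq:LN} in the form $w=(1+z)/\vr$. After multiplication by $\vr^3$, the equation takes the Fuchsian form
\begin{equation}\label{eq:z}
\vr^2\Delta z-2\vr\nabla\vr\cdot\nabla z-4z=6z^2+2z^3-\kappa(1+z),
\end{equation}
where, by \eqref{eq:rho},
\[
\kappa=2|\nabla\vr|^2-\vr\Delta\vr+m-2=2u\cdot(G-I)u-F\cdot\Delta F.
\]
By \eqref{eq:dec}, $|\kappa|\leq C_0\vr^\alpha$, and $\vr^j|\nabla^j\kappa|\leq C_j\vr^\alpha$ for every $j$. For $z=\vr^\alpha$, the left-hand side of \eqref{eq:z} equals
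\[
\bigl[\alpha(\alpha+m-3)-4+O(\vr^\alpha)\bigr]\vr^\alpha.
\]
Take a ball $B$ about the origin in which this is at most $-3\vr^\alpha$, and in which $C_0\vr^\alpha\leq\frac13$. Then $C_0\vr^\alpha$ is a super-solution of \eqref{eq:z} in $B\setminus\Sigma$, and $-C_0\vr^\alpha$ is a sub-solution.

Exhaust $B\setminus\Sigma$ by smooth domains. On each of them, there is a solution with zero boundary values which lies between these barriers. By interior estimates, a subsequence converges to a solution $z$ in $B\setminus\Sigma$. The same estimates, on balls of radius comparable to $\vr$, give $\vr^j|\nabla^jz|\leq C_j\vr^\alpha$ in a smaller ball, for all $j\geq0$.

Let $V=u/w=F/(1+z)$. It solves \eqref{eq:V}, by \eqref{eq:fr}. Moreover, $\vr^{j-1}|\nabla^j(V-F)|\leq C_j\vr^\alpha$ for all $j\geq0$, which implies the other assertions of Theorem \ref{th:III}.

\section{The $(\zeta,y)$ coordinates and proof of Theorem \ref{th:IV}}\label{sec:an}

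We use a partial hodograph transformation, as in \cite{KN}, and then Angenent's parameter trick \cite{An}, localized as in \cite{EPS,KRS}.

\subsection{The equation for $h$}
The map $x\mapsto(\zeta,y)=(V(x),y)$ is of class $C^{1+\alpha}$, and its differential at the origin is the identity. This defines $h$, with $h(0)=0$ and $\nabla h(0)=0$. We now write $r=|\zeta|$ and $\theta=\zeta/r$, and understand $S$, $L'$ and $X$ in the variables $(\zeta,y)$. In these coordinates, $u=\theta$ and $\Sigma=\{r=0\}$. From \eqref{eq:dec},
\begin{equation}\label{eq:hb}
r^{j-1}|\nabla^jh|\leq C_jr^\alpha\quad(j\geq2).
\end{equation}

Let $J=(I-\nabla_\zeta h)^{-1}$. Differentiating $V=\xi+h(V,y)$ with respect to $x$, we find
\begin{equation}\label{eq:J}
\nabla V=(J,J\nabla_yh),\qquad\Delta V=J\sum g^{ij}\pa_{ij}h,
\end{equation}
where $(g^{ij})$ is the Gram matrix of the gradients of the components of $(V,y)$. Put $U(h)=(\nabla h,r\nabla^2h)$. Then $G_V-I$ and $|V|\Delta V$ are functions $H$ and $M$ of $U(h)$ alone, analytic near zero, with
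\[
H=S(h)+O(|U|^2),\qquad M=r\Delta h+O(|U|^2).
\]
Theorem \ref{th:III} says that $M=2H\theta$, and that $H=0$ for $r=0$. Equivalently,
\begin{equation}\label{eq:h}
\bigl(M-2(H-H_0)\theta,\;H_0\bigr)=0.
\end{equation}
This system is invariant under $h\mapsto s^{-1}h(s\,\cdot)$. By \eqref{eq:hb}, $U(h)$ is of class $C^\alpha$, and it vanishes at the origin. We may therefore assume that $h$ is defined on $\cQ=\{r\leq2,\ |y|\leq2\}$, and that $\|U(h)\|_{C^\alpha(\cQ)}\leq\eta$, for a small $\eta$ to be fixed.

\subsection{Analytic dependence on parameters}
The next lemma replaces the implicit function theorem. It requires no surjectivity, because the solutions are given in advance.

\begin{lemma}\label{lem:an}
Let $\mathcal B$ be a ball about zero in a Banach space. Let $\Phi(f,\lambda)$ be an analytic map into a Banach space, defined for $f\in\mathcal B$ and small $\lambda\in\RR^k$, such that
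\begin{equation}\label{eq:inj}
\|f-f'\|\leq C\|\Phi(f,\lambda)-\Phi(f',\lambda)\|\quad\text{for }f,f'\in\mathcal B.
\end{equation}
If $f_\lambda\in\mathcal B$ satisfies $\Phi(f_\lambda,\lambda)=0$ and $f_0=0$, then $\lambda\mapsto f_\lambda$ is analytic near zero.
\end{lemma}
\begin{proof}
Write $\Phi=Tf+N(f,\lambda)$, where $T=\pa_f\Phi(0,0)$. By \eqref{eq:inj}, $\|f\|\leq C\|Tf\|$, so $T$ has closed range. Suppose that $g(\lambda)$ is a polynomial of degree less than $j$, with $g(0)=0$ and
\[
\Phi(g(\lambda),\lambda)=q_j(\lambda)+O(|\lambda|^{j+1}),
\]
where $q_j$ is a homogeneous polynomial of degree $j$. For $j=1$, we take $g=0$. By \eqref{eq:inj}, $f_\lambda-g(\lambda)=O(|\lambda|^j)$, and hence
\[
T(f_\lambda-g(\lambda))=-q_j(\lambda)+O(|\lambda|^{j+1}).
\]
Replacing $\lambda$ by $s\lambda$, dividing by $s^j$, and letting $s\to0$, we see that $q_j$ takes its values in the range of $T$. We may thus replace $g$ by $g-T^{-1}q_j$, and continue.

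We obtain a formal series $g$ with $Tg=-N(g,\lambda)$. Let $\widehat N(\tau,\lambda)$ be the convergent scalar series formed with the norms of the multilinear coefficients of $N$. It satisfies $\widehat N(0,0)=\pa_\tau\widehat N(0,0)=0$. By induction, $g$ is majorized by the analytic solution $\tau(\lambda)$ of $\tau=C\widehat N(\tau,\lambda)$, $\tau(0)=0$. Hence $g$ converges, $\Phi(g(\lambda),\lambda)=0$, and $g(\lambda)=f_\lambda$ by \eqref{eq:inj}.
\end{proof}

\subsection{Proof of Theorem \ref{th:IV}}
Fix $\chi\in C_c^\infty(B_1)$, equal to one on $B_{1/2}$. For small $\lambda\in\RR^k$, the diffeomorphism
\[
\Psi_\lambda(\zeta,y)=(\zeta,\,y+\chi(\zeta,y)\lambda)
\]
preserves $r$ and $\theta$. Define vector fields $\pa_i^\lambda$ by $\pa_i^\lambda(g\circ\Psi_\lambda)=(\pa_ig)\circ\Psi_\lambda$. Their coefficients are the entries of $(\nabla\Psi_\lambda)^{-1}$, so they are smooth and depend analytically on $\lambda$. Put $U_\lambda(g)=(\pa_i^\lambda g,\,r\pa_i^\lambda\pa_j^\lambda g)$.

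For small $f\in X$, let $\Phi(f,\lambda)$ be the left-hand side of \eqref{eq:h}, with $H$ and $M$ evaluated at $U_\lambda(h+f)$. Since $C^\alpha(\cQ)$ is a Banach algebra on which $H\mapsto(H-H_0)\theta$ is bounded, $\Phi$ is analytic with values in $C^\alpha(\cQ)$.

The map $f_\lambda=h\circ\Psi_\lambda-h$ belongs to $X$, and $\|f_\lambda\|_X<C_1\eta$ for a constant $C_1$. We have $\Phi(f_\lambda,\lambda)=0$, because $U_\lambda(h\circ\Psi_\lambda)=U(h)\circ\Psi_\lambda$.

On the ball $\mathcal B$ of radius $C_1\eta$, the derivative $\pa_f\Phi$ differs from $f\mapsto(L'f,S(f)_0)$ by an operator of norm $O(\eta+|\lambda|)$. Outside $B_1$, we have $L'f=2S(f)_0\theta$, so the norms on $\cQ$ control the right-hand side in Theorem \ref{th:L}. That theorem gives \eqref{eq:inj} if $\eta$ and $\lambda$ are small.

By Lemma \ref{lem:an}, $\lambda\mapsto f_\lambda\in X$ is analytic, with a majorant depending only on $n$ and $\alpha$. On $B_{1/2}$, we have $f_\lambda(\zeta,y)=h(\zeta,y+\lambda)-h(\zeta,y)$, and the norm of $X$ controls that of $C^1$. Theorem \ref{th:IV} follows.

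\section{A gradient inequality and proof of Theorem \ref{th:V}}\label{sec:loj}

Here $n=4$, $m=2$, and we take $\alpha=9/10$. Constants may depend on $\psi$. By (C) and (D), every singular point of $\psi$ other than the origin is in $\Sigma_*(\psi)$. By Theorem \ref{th:II}, $\psi$ therefore has finitely many singular points $\omega_1,\dots,\omega_N$ on the unit sphere $S^3$, possibly none. Its renormalized unknown $F_\psi$, restricted to $S^3$, has an isometric differential $A_i$ at $\omega_i$.

For $v:S^3\to S^2$, write $\cE(v)=\int_{S^3}|\nabla v|^2$ and $\tau(v)=\Delta_{S^3}v+|\nabla v|^2v$.

\subsection{The inequality on the sphere}
Let $\sigma$ be a smooth positive function on $S^3\setminus\{\omega_i\}$, equal to $\dist(\cdot,\omega_i)$ near $\omega_i$. Let $C^{j+1/2}_\mu$ be the space of functions whose scale-invariant $C^{j+1/2}$ norm, on balls of radius comparable to $\sigma$, is $O(\sigma^\mu)$. Fix $\mu=1/10$, and let $W$ and $W'$ be the spaces of sections of $\psi^*TS^2$ of class $C^{2+1/2}_\mu$ and $C^{1/2}_{\mu-2}$.

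To move the singular points, take cut-off functions $\chi_i$ with disjoint supports, equal to one near $\omega_i$. For small $b=(b_i)\in\mathfrak{so}(4)^N$ and $w\in W$, put
\[
\Xi_b(\omega)=\exp\Bigl(\sum\chi_i(\omega)b_i\Bigr)\omega,\qquad
v_{b,w}=\frac{\psi+w}{|\psi+w|}\circ\Xi_b^{-1},
\]
\[
\cE(b,w)=\cE(v_{b,w}),\qquad\cT(b,w)=P_\psi\bigl(\tau(v_{b,w})\circ\Xi_b\bigr).
\]

\begin{lemma}\label{lem:loj}
There is a $\gamma_0\in(0,1]$ such that $|\cE(b,w)-\cE(\psi)|\leq C\|\cT(b,w)\|_{W'}^{1+\gamma_0}$ for small $(b,w)$.
\end{lemma}
\begin{proof}
The pull-back of the round metric by $\Xi_b$ depends analytically on $b$, and is the round metric near the $\omega_i$. Hence $\cE$ is analytic. Likewise, $\sigma^2\cT$ is an analytic function of $b$, $w$, $\sigma\nabla w$ and $\sigma^2\nabla^2w$, with coefficients bounded in $C_0^{1/2}$, and it vanishes near the $\omega_i$ when $w=0$. So $\cT$ is analytic with values in $W'$.

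We first show that
\begin{equation}\label{eq:dE}
\|d\cE(b,w)\|\leq C\|\cT(b,w)\|_{W'}.
\end{equation}
Let $v=v_{b,w}$, and note that $|\tau(v)\circ\Xi_b|\leq2|\cT|$. We integrate by parts outside balls of radius $s$ about the singular points, and let $s\to0$. For variations of $w$, the boundary terms are $O(s^{1+\mu})$, and the bound is immediate. A variation of $b$ is a variation of the domain by a smooth vector field $Y$. Up to sign, its boundary terms are integrals of $|\nabla v|^2\,Y\cdot\nu-2\pa_\nu v\cdot\pa_Yv$, where $\nu$ is the unit normal. They vanish for a model and a constant field, so they are $O(s^\mu)$. The remaining term is a multiple of $\int\tau(v)\cdot\pa_Yv$, and $\sigma^{\mu-3}$ is integrable. This proves \eqref{eq:dE}.

The Jacobi operator $\pa_w\cT(0,0)$ is elliptic. By \eqref{eq:dec}, near $\omega_i$, it is asymptotic with all derivatives to the Jacobi operator of $x/|x|$ in $\RR^3$. Such an operator is Fredholm from $W$ to $W'$ provided that $\mu$ is not the real part of an indicial root \cite{LM,MP}. By Section \ref{sec:L}, these roots solve $\nu(\nu+1)=l(l+1)-2$, $l\geq1$. They are real, and none lies in $(0,1)$.

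Let $\Pi$ be a projection of $W'$ onto the range of this operator, and $\pi$ a projection of $W$ onto its kernel. Then $(b,w)\mapsto(b,\pi w,\Pi\cT)$ is an analytic local diffeomorphism. Thus $\{\Pi\cT=0\}$ is a finite-dimensional analytic manifold, and every small $z=(b,w)$ is within $C\|\cT(z)\|$ of a point $z'$ on it. On the segment $[z,z']$, we have $\|\cT\|\leq C\|\cT(z)\|$. By \eqref{eq:dE}, $|\cE(z)-\cE(z')|\leq C\|\cT(z)\|^2$. Finally, \L ojasiewicz's inequality \cite{Lo} on this manifold gives $|\cE(z')-\cE(\psi)|\leq C\|d\cE(z')\|^{1+\gamma_0}$ for some $\gamma_0\in(0,1]$, and we use \eqref{eq:dE} again.
\end{proof}

\subsection{The restriction of $u$ to the sphere}
Let $u$ be as in Theorem \ref{th:V}. Put $D=x\cdot\nabla$, and let $e$ be any small positive number with $e\geq\|Du\|_{L^2(B_2\setminus B_{1/2})}$. This norm is $O(\ep)$, since $D\psi=0$.

As $\ep\to0$, $u$ converges smoothly to $\psi$ away from $\Sigma(\psi)$. By the degree argument of Lemma \ref{lem:gap}, it has singular points tending to $\omega_i$, and Theorems \ref{th:II}--\ref{th:IV} apply at any such point, at a fixed scale. In particular, $F\to F_\psi$ in $C^1$ near $\omega_i$. Hence $u$ has exactly $N$ singular points $\omega_i'$ on $S^3$, with $\omega_i'\to\omega_i$, and $\Sigma$ is transversal to $S^3$. Let $\sigma'$ be defined like $\sigma$, with $\omega_i'$ in place of $\omega_i$.

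\begin{lemma}\label{lem:slice}
For every $\eta\in(0,\frac1{10}]$, there is a $C$ such that
\[
|DF(\omega_i')|\leq Ce^{3/5},\qquad
\sigma'^2\,|\tau(u|_{S^3})|\leq C\bigl(e^{6/5}+e^{1-\eta}\sigma'^{2/5}\bigr).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:hm}, $\tau(u|_{S^3})=-P_u(D^2u+2Du)$. Away from the $\omega_i$, all derivatives of $u$ are bounded, and interpolation gives $|Du|+|D^2u|\leq Ce^{1-\eta}$.

Near $\omega_i'$, use the coordinates $(\zeta,y)$ of Theorem \ref{th:IV}, centered at that point. On $S^3$, $r$ is comparable to $\sigma'$. We have $D=\beta\cdot\nabla_\zeta+c\,\pa_y$, where $\beta=DV$ and $c$ is bounded. Since $u=\theta$, we find $Du=q/r$, with $q=P\beta$. Therefore
\begin{equation}\label{eq:DD}
r^2(|Du|+|D^2u|)\leq C|\beta|\,(|q|+r|\nabla_\zeta q|)+Cr\,(|q|+|\pa_yq|).
\end{equation}
By \eqref{eq:J}, $\beta$ is an analytic function of $\zeta$, $y$, $h$ and $\nabla h$. By \eqref{eq:hb},
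\begin{equation}\label{eq:beta}
|\beta-\beta_0|+r|\nabla_\zeta\beta|\leq Cr^{9/10},\qquad\beta_0=\beta(0,y).
\end{equation}

Consider $q$, on the region $s/4<r<4s$, as a function of $(\zeta/s,y)$. Its derivatives of all orders in $y$ are bounded, by Theorem \ref{th:IV}. So are those in $\zeta/s$, by \eqref{eq:hb}. Mixed derivatives are then bounded in the interior, by the elliptic estimates for $\Delta_{\zeta/s}^j+\pa_y^{2j}$. In these variables, $\|q\|_{L^2}\leq Ces^{-1/2}$. By interpolation,
\begin{equation}\label{eq:q}
|q|+r|\nabla_\zeta q|+|\pa_yq|\leq C(er^{-1/2})^{1-\eta}.
\end{equation}

Taking $r=e^{2/3}$ and $\theta\perp\beta_0$ in \eqref{eq:beta} and \eqref{eq:q}, we obtain $|\beta_0|\leq Ce^{3/5}$. This is the first assertion, since $\nabla V=\nabla F$ on $\Sigma$.

The last term of \eqref{eq:DD} is at most $Ce^{1-\eta}r^{1/2}$. If $r\geq e^{2/3}$, then $|\beta|\leq Cr^{9/10}$, and the other term is at most $Ce^{1-\eta}r^{2/5}$, by \eqref{eq:q}. If $r\leq e^{2/3}$, then $|\beta|+r|\nabla_\zeta\beta|\leq Ce^{3/5}$, and that term is at most $Ce^{6/5}$.
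\end{proof}

\subsection{Proof of Theorem \ref{th:V}}
The differential $A_i'$ of $F|_{S^3}$ at $\omega_i'$ satisfies
\[
A_i'A_i'^T=I-DF(\omega_i')\otimes DF(\omega_i')=I+O(e^{6/5}).
\]
There is therefore a diffeomorphism $\Upsilon$ of $S^3$, fixing the $\omega_i'$ and within $C_je^{6/5}$ of the identity in every $C^j$, such that $F\circ\Upsilon$ has an isometric differential at each $\omega_i'$. Let $v=u\circ\Upsilon$. Then $\cE(v)=\cE(u|_{S^3})+O(e^{6/5})$, and $\tau(v)$ obeys the bound of Lemma \ref{lem:slice}, because $\sigma'|\nabla u|+\sigma'^2|\nabla^2u|\leq C$.

The group $SO(4)$ acts simply transitively on the oriented frames of $S^3$. So there is a small $b$ such that $\Xi_b(\omega_i)=\omega_i'$, and such that $F\circ\Upsilon\circ\Xi_b$ has differential $A_i$ at $\omega_i$. By \eqref{eq:dec}, $v=v_{b,w}$ for a section $w$ with $\sigma^j|\nabla^jw|\leq C_j\sigma^{9/10}$ for all $j$. As $\ep\to0$, $w$ tends to zero away from the $\omega_i$, and therefore in $W$. Thus Lemma \ref{lem:loj} applies.

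The bounds on $w$ also give
\begin{equation}\label{eq:Tj}
\sigma^{j+2}|\nabla^j\cT(b,w)|\leq C_j\sigma^{9/10}\quad(j\geq0).
\end{equation}
Since $\min(\sigma^{9/10},e^{6/5})\leq\sigma^{3/20}e$, we deduce that
\[
\sigma^2|\cT|\leq C\min(\sigma^{9/10},e^{6/5})+Ce^{1-\eta}\sigma^{2/5}\leq Ce^{1-\eta}\sigma^\mu.
\]
Interpolation with \eqref{eq:Tj} yields $\|\cT\|_{W'}\leq Ce^{1-2\eta}$. Choose $\eta$ so that $(1-2\eta)(1+\gamma_0)>1$. Lemma \ref{lem:loj} then gives, for some $\gamma\in(0,\frac15]$,
\[
|\cE(u|_{S^3})-\cE(\psi)|\leq Ce^{1+\gamma}.
\]

Both sides of \eqref{eq:poh} are continuous at $\rho=1$, because $|\nabla u|\leq C/d$ near $\Sigma$, and $\Sigma$ is transversal to $S^3$. Hence $2\int_{B_1}|\nabla u|^2\leq\cE(u|_{S^3})$, while $2\int_{B_1}|\nabla\psi|^2=\cE(\psi)$. Letting $e$ decrease to $\|Du\|_{L^2(B_2\setminus B_{1/2})}$, we obtain Theorem \ref{th:V}.

\section{Proof of main results and concluding remarks}\label{sec:end}

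\subsection{Proof of Theorem \ref{th:1}}
Near a point of $\Sigma_*$, Theorem \ref{th:II} shows that $u=F/|F|$, where $F$ is of class $C^{1+\alpha}$, and $A=\nabla F$ satisfies $AA^T=I$ on $\Sigma=F^{-1}(0)$. The tangent map at every nearby singular point $p$ is therefore $A(p)x/|A(p)x|$. Hence $\Sigma_*$ is open in $\Sigma$. The expansion of $u$ follows from Taylor's formula for $F$, and $\alpha<1$ was arbitrary.

In the coordinates of Theorem \ref{th:IV}, $\Sigma$ is the graph $\xi=-h(0,y)$, which is analytic. By \eqref{eq:J}, $A$ is an analytic function of $\nabla h(0,y)$, so it is analytic too.

The dimension bound is (D). Finally, let $k=1$, and suppose that points $p_i\in\Sigma\setminus\Sigma_*$ tend to $p\in\Omega$, with $\rho_i=|p_i-p|>0$. Along a subsequence, $u(p+\rho_i\,\cdot)$ tends to a tangent map $\psi$, and $(p_i-p)/\rho_i$ tends to a singular point of $\psi$ on the unit sphere. By (C) and (D), this point belongs to $\Sigma_*(\psi)$. For large $i$, $(H_\ep)$ then holds at $p_i$, after a rigid motion and a dilation. Theorem \ref{th:II} gives $p_i\in\Sigma_*$, a contradiction.

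\subsection{Proof of Theorem \ref{th:2}}
We use the summation argument of \cite{S1}. Take $p=0$, and put
\[
u_j=u(2^{-j}\,\cdot),\qquad\Theta_j=\Theta(u;0,2^{-j})-\Theta(u;0),\qquad e_j=\|Du_j\|_{L^2(B_2\setminus B_{1/2})}.
\]
Let $\|\cdot\|$ be the norm of $L^2(B_2\setminus B_1)$. By \eqref{eq:mon} and integration along rays,
\[
e_j^2\leq C(\Theta_{j-1}-\Theta_{j+1}),\qquad\|u_{j+1}-u_j\|\leq Ce_j.
\]
Let $\psi$ be a subsequential limit of $u_j$. All such limits are homogeneous. By (B), there is therefore an $\ep'>0$ such that Theorem \ref{th:V} applies to $u_j$ whenever $j$ is large and $\|u_j-\psi\|\leq\ep'$. For such $j$, we have $\Theta_j^\nu\leq Ce_j$, where $\nu=1/(1+\gamma)\in(\frac12,1)$. We claim that
\begin{equation}\label{eq:sum}
e_j\leq C\bigl(\Theta_{j-1}^{1-\nu}-\Theta_{j+1}^{1-\nu}\bigr).
\end{equation}
If $\Theta_{j+1}\leq\frac12\Theta_{j-1}$, this follows from $e_j\leq C\Theta_{j-1}^{1/2}$. Otherwise, $0<\Theta_{j-1}^\nu\leq Ce_j$, so that $e_j\leq C(\Theta_{j-1}-\Theta_{j+1})\Theta_{j-1}^{-\nu}$, and \eqref{eq:sum} follows by concavity.

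Start from a large $j_0$ for which $\|u_{j_0}-\psi\|$ is small. Summing \eqref{eq:sum}, we see by induction that
\[
\|u_j-\psi\|\leq\|u_{j_0}-\psi\|+C\Theta_{j_0-1}^{1-\nu}\leq\ep'\quad\text{for all }j\geq j_0.
\]
The middle expression can be made arbitrarily small, so $u_j\to\psi$. Since $\psi$ is homogeneous, it is the only tangent map.

On $\overline B_2\setminus B_{1/2}$, the convergence is smooth away from the rays through the $\omega_i$. Near these rays, the renormalized unknowns converge in $C^1$, by Theorem \ref{th:II}. The singular set of $u_j$ in this annulus thus consists of $N$ arcs, which converge in $C^1$ to the rays. Near the origin, $\Sigma\setminus\{0\}$ is therefore made of $N$ arcs whose unit tangents tend to the $\omega_i$. They lie in $\Sigma_*$, and are analytic by Theorem \ref{th:1}.

\subsection{Concluding remarks}
We close with the scope and limits of the method.
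\begin{itemize}
\item As in \cite{Ki}, the regularity comes from an unknown which stays bounded, and from a degenerate equation which carries more information than scaled interior estimates. Here that unknown also provides coordinates in which the singular set is flat.
\item For $m=2$, stationarity acts as the free boundary condition \eqref{eq:neu}. For $m=3$, no such condition is needed.
\item We do not decide whether $\Sigma\setminus\Sigma_*$ can be nonempty. Uniqueness of tangent maps on that set is proved here only for $n=4$ and $m=2$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{115} (1990), 91--107.

\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} \textbf{107} (1986), 649--705.

\bibitem{EPS} J. Escher, J. Pr\"uss and G. Simonett, A new approach to the regularity of solutions for parabolic equations, in \emph{Evolution Equations}, Dekker, 2003, 167--190.

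\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{HL} R. Hardt and F.-H. Lin, The singular set of an energy minimizing map from $B^4$ to $S^2$, \emph{Manuscripta Math.} \textbf{69} (1990), 275--289.

\bibitem{Ki} S. Kichenassamy, Boundary behavior in the Loewner-Nirenberg problem, \emph{J. Funct. Anal.} \textbf{222} (2005), 98--113.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{4} (1977), 373--391.

\bibitem{KRS} H. Koch, A. R\"uland and W. Shi, The variable coefficient thin obstacle problem: higher regularity, \emph{Adv. Differential Equations} \textbf{22} (2017), 793--866.

\bibitem{Kr} B. Krummel, Constant frequency and the higher regularity of branch sets, arXiv preprint, 2014.

\bibitem{LM} R. Lockhart and R. McOwen, Elliptic differential operators on noncompact manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{12} (1985), 409--447.

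\bibitem{Lo} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes, 1965.

\bibitem{Lu} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, \emph{Indiana Univ. Math. J.} \textbf{37} (1988), 349--367.

\bibitem{MP} V. G. Maz'ya and B. A. Plamenevskii, Estimates in $L_p$ and in H\"older classes and the Miranda-Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary, \emph{Math. Nachr.} \textbf{81} (1978), 25--82.

\bibitem{Mi} M. Mi\'skiewicz, On H\"older regularity of the singular set of energy minimizing harmonic maps into closed manifolds, \emph{Calc. Var. Partial Differential Equations} \textbf{59} (2020).

\bibitem{NV} A. Naber and D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math.} \textbf{185} (2017), 131--227.

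\bibitem{Na} T. Nakajima, Singular points of harmonic maps from 4-dimensional domains into 3-spheres, \emph{Duke Math. J.} \textbf{132} (2006), 531--543.

\bibitem{SU1} R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, \emph{J. Differential Geom.} \textbf{17} (1982), 307--335.

\bibitem{SU2} R. Schoen and K. Uhlenbeck, Regularity of minimizing harmonic maps into the sphere, \emph{Invent. Math.} \textbf{78} (1984), 89--100.

\bibitem{S1} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} \textbf{118} (1983), 525--571.

\bibitem{S2} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} \textbf{38} (1993), 585--652.

\bibitem{S3} L. Simon, Rectifiability of the singular set of energy minimizing maps, \emph{Calc. Var. Partial Differential Equations} \textbf{3} (1995), 1--65.

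\bibitem{S4} L. Simon, Theorems on the regularity and singularity of minimal surfaces and harmonic maps, in \emph{Lectures on Geometric Variational Problems}, Springer, 1996.

\bibitem{S5} L. Simon, \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}, Birkh\"auser, 1996.

\bibitem{S6} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} \textbf{5} (1997), 391--407.

\bibitem{S7} L. Simon, Stable minimal hypersurfaces in $\RR^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\RR^\ell$, \emph{Ann. of Math.} \textbf{197} (2023), 1205--1234.

\bibitem{SWX} A. Sun, Z. Wang and J. Xue, Regularity of cylindrical singular sets of mean curvature flow, arXiv:2509.01707.

\bibitem{W} B. White, Nonunique tangent maps at isolated singularities of harmonic maps, \emph{Bull. Amer. Math. Soc.} \textbf{26} (1992), 125--129.

\end{thebibliography}

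\end{document}
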